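\documentclass[11pt,letterpaper]{article}

\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\gain}{\operatorname{gain}}
\newcommand{\wid}{\operatorname{width}}
\newcommand{\vc}{\operatorname{vc}}
\newcommand{\E}{\mathbb E}
\newcommand{\NN}{\mathcal N}
\newcommand{\KK}{\mathcal K}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{A $\bigl(2-\Omega(\sqrt{\log\log n/\log n})\bigr)$-Approximation for\\
Weighted Ultrametric Embedding with Outliers}
\author{Claude}
\date{Autonomous unpublished manuscript}

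\begin{document}
\maketitle

\begin{abstract}
Given an $n$-point metric with nonnegative point weights, we want to delete
points of least total weight so that an ultrametric remains. Fan recently gave
a $5/2$-approximation for this problem. We give a deterministic polynomial time
algorithm with ratio $2-\Omega(\sqrt{\log\log n/\log n})$, and obtain the same
ratio for deletion to a tree metric. The problem contains Vertex Cover, so no
constant ratio below $2$ is possible under the Unique Games Conjecture.
\end{abstract}

\section{Introduction}

Three points of a metric space form a \emph{violation} if one of their
distances exceeds the other two. A metric without violations is an
\emph{ultrametric}. In \emph{Weighted Ultrametric Embedding with Outliers} we
are given an $n$-point metric space $(X,\rho)$ and weights $w_v\ge0$. We seek a
set $A\subseteq X$ that meets every violation and minimizes
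$w(A)=\sum_{v\in A}w_v$.

Sidiropoulos, Wang and Wang~\cite{sww} gave a $3$-approximation for unit
weights and showed that ratios $2-\varepsilon$ are UGC-hard. Fan~\cite{fan}
reached $5/2$ for arbitrary weights. That algorithm removes the small
configurations in which violations of different scales meet, and this removal
is what costs $5/2$. A ratio below $2$ faces a further obstacle. For Vertex
Cover, the best such ratios come from semidefinite programming, which controls
pairs of points. Here the constraints involve triples and are spread over as
many as $\binom n2$ scales. We show that pairwise information suffices, and
that it can be rounded with no loss from the number of scales.

\subsection{Results}

Let $\OPT$ be the least weight of a feasible deletion set.

\begin{theorem}[Main result]\label{thm:main}
There are a constant $c>0$ and a deterministic polynomial time algorithm with
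the following guarantee. On a rational metric space $(X,\rho)$ with $n\ge3$
points and nonnegative rational weights, it finds $A\subseteq X$ such that
$(X\setminus A,\rho)$ is an ultrametric and
\[
 w(A)\le\left(2-c\sqrt{\frac{\log\log n}{\log n}}\right)\OPT .
\]
\end{theorem}

\begin{corollary}\label{cor:tree}
The same holds for deleting a minimum weight set of points so that the rest
embeds isometrically into an edge-weighted tree.
\end{corollary}

Weighted Vertex Cover reduces to the ultrametric problem with twice as many
points and no loss in the ratio: attach to each vertex a pendant vertex of the
same weight, and use distance $1$ on edges and $2$ on nonedges. The leading
constant $2$ is therefore optimal under the UGC~\cite{kr}, and, by a recent
preprint~\cite{openai}, under $\mathrm P\ne\mathrm{NP}$. We do not prove that
the second-order term is optimal, but any improvement to it would apply to
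Vertex Cover as well. Our running time is a much larger polynomial than the
$O(n^5)$ of~\cite{fan}, and the constants are not optimized.

\subsection{Approach}

We work with a proposed list of probabilities that each point, and each pair,
is retained. The \emph{bias} of a point retained with probability $y_v$ is
$z_v=2y_v-1$. Retaining weight $\sum_v w_vz_v$ gives ratio exactly $2$, so we
must retain slightly more. Whenever the rounding fails, it finds $O(\log n)$
points on which the proposed probabilities are impossible. This gives a cutting
plane for the ellipsoid method.

The rounding uses a tree of twin classes of the threshold graphs. Choosing
pairwise nonadjacent children at every node produces an ultrametric. On the
points of bias above $\theta>0$, this retains at least their total bias-weighted
mass plus a surplus linear in $\theta$ (Section~\ref{sec:threshold}). Some
threshold $\theta$ then succeeds, unless nearly all the fractional cost lies on
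points of bias close to $0$ or $1$.

In the remaining case we apply two projections to the points of nearly zero
bias (Section~\ref{sec:zero}). The first makes all degrees between twin classes
$O(\log n)$. The second uses this degree bound to find a subset on which the
tree rounding keeps a $(\log n)^{-o(1)}$ fraction of the weight. What it keeps
is compatible with all points of bias close to $1$.

\subsection{Related work}

Like Fan~\cite{fan}, we use threshold graphs, true twins, and the work of
Aprile, Drescher, Fiorini and Huynh~\cite{aprile} on Cluster Vertex Deletion.
We use their structural theorem in place of their $2$-approximation algorithm.
Our inequality for cliques is a probabilistic form of a cost function of
Fiorini, Joret and Schaudt~\cite{fjs}. Local search on squared weights is due to
Berman~\cite{berman}, and the use of a rounding procedure as a separation oracle
follows Carr et al.~\cite{carr}.

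Karakostas~\cite{karakostas} obtained ratio $2-\Omega(1/\sqrt{\log n})$ for
Vertex Cover from the structure theorem of Arora, Rao and Vazirani~\cite{arv}.
Our first projection follows this idea. The extra factor $\sqrt{\log\log n}$
comes from accepting a smaller set in exchange for a larger separation. That
trade-off is known from Chang, Naor and Ren~\cite{cnr}.
Appendix~\ref{app:separation} proves the deterministic version we need, by the
chaining argument of~\cite{arv,lee} in the style of~\cite{bs,rothvoss}. The
second projection is related to halfspace rounding in graphs of small
degree~\cite{kms,halperin}, and uses heavy paths~\cite{st}.

\section{Violations and local consistency tests}\label{sec:tests}

\subsection{Notation and input model}

Let $0=r_0<r_1<\dots<r_h$ be the values of $\rho$. The \emph{threshold graph}
$G_i$ joins distinct points at distance at most $r_i$. A triple is a violation
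exactly when it induces a three-vertex path $P_3$ in some $G_i$. Two vertices of
a graph are \emph{twins} if they have the same closed neighborhood. Replacing
vertices of an induced $P_3$ by twins gives an induced $P_3$.

Until Section~\ref{sec:time}, the weights are integers between $0$ and $3n^2$.
We assume that $n$ exceeds a large absolute constant, since smaller instances
can be solved by exhaustive search. Logarithms without a base are natural. Put
\[
 \lambda=\Bigl\lfloor\sqrt{\tfrac1{500}\log\log n}\Bigr\rfloor,\quad
 L=\Bigl\lfloor\frac{\sqrt{\log n}}\lambda\Bigr\rfloor,\quad
 \Delta=\frac1{128L},\quad \gamma=\frac\Delta{16},\quad
 t=\lceil\log\log n\rceil^{-2}.
\]
Let $\delta$ be the largest integer power of $2$ that is at most $\gamma/96$,
and let $\eta=48\delta$. Then $\Delta,\gamma,\delta,\eta$ are all
$\Theta(\sqrt{\log\log n/\log n})$, and
\[
 2\eta\le\gamma\le t\le 1/10 .
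\]

\subsection{Tests and cuts}

For an ultrametric subset $U\subseteq X$, let $y^U$ be the matrix with
$y^U_{uv}=1$ if $u,v\in U$ and $y^U_{uv}=0$ otherwise. Fix an arbitrary
symmetric rational matrix $y$ indexed by $X$, and write
\[
 y_v=y_{vv},\qquad z_v=2y_v-1,\qquad
 T=\sum_v w_v(1-z_v)=2\sum_v w_v(1-y_v).
\]
A \emph{cut} is a linear inequality that every $y^U$ satisfies and $y$ violates.
Most of the paper is the proof of the following statement.

\begin{proposition}[Round or cut]\label{prop:round}
Given $y$, one can find in deterministic polynomial time either a cut or an
ultrametric subset $U$ with $w(X\setminus U)\le(1-\delta)T$.
\end{proposition}

To \emph{test} a set $S\subseteq X$ is to decide whether the restriction of $y$
to $S\times S$ is a convex combination of the restrictions of the $y^U$, over
ultrametric $U\subseteq S$. For $|S|=O(\log n)$ this is a linear program of
polynomial size. If the test fails, duality gives a cut, because subsets of
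ultrametrics are ultrametrics. If it passes, we get an explicit distribution of
a random ultrametric $\mathbf U\subseteq S$ with
\[
 \Pr[u,v\in\mathbf U]=y_{uv}\qquad(u,v\in S).
\]
Below, ``unless a cut is found'' means that a deterministic polynomial time
procedure, given in the proof, returns a cut whenever the conclusion fails.

We begin with two \emph{initial checks}. First, test every set of at most three
points. Second, check that the matrix
$\Gamma(y)=(4y_{uv}-2y_u-2y_v+1)_{u,v}$ is positive semidefinite. Each
$\Gamma(y^U)$ is the outer product of a $\pm1$ vector with itself. Hence a vector
$a$ with $a^{\mathsf T}\Gamma(y)a<0$, which Gaussian elimination finds if one
exists, gives a cut. From now on we assume that both checks pass.

In particular $|z_v|\le1$, and $\Gamma(y)$ is the Gram matrix of unit vectors
$b_v$ with
\begin{equation}\label{eq:antipodal}
 \|b_u+b_v\|^2=8y_{uv}-2z_u-2z_v\qquad(u,v\in X).
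\end{equation}
Squared distances among the vectors $\pm b_v$ obey the triangle inequality.
Indeed, on a tested triple, each is four times the probability that two $\pm1$
random variables differ.

The \emph{bias} of an event $E$ is $\beta(E)=2\Pr[E]-1$. If $E,F,F'$ are events
that never all occur, then
\begin{align}
 \beta(E\cup F)&\ge\beta(E)+\beta(F)+\beta(F'),\label{eq:add}\\
 \beta(E\cup F)&\ge\beta(E)+2\Pr[F\cap F'].\label{eq:overlap}
\end{align}
The first inequality follows from $\Pr[E\cap F]\le1-\Pr[F']$, and the second
from $F\cap F'\subseteq F\setminus E$.

\section{Twin classes and threshold rounding}\label{sec:threshold}

\subsection{The class tree}

Let $\varnothing\ne Z\subseteq X$. Two points belong to the same
\emph{level-$i$ class of $Z$} if they have the same closed neighborhood in
$G_j[Z]$ for every $j\ge i$. The level-$0$ classes are singletons, the only
level-$h$ class is $Z$, and each level refines the next. The classes thus form a
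rooted tree, in which equal sets at different levels are different nodes.

A level-$i$ class is a clique of $G_i$. Between two such classes, $G_i$ has all
possible edges or none. Let $H_i(Z)$ be the resulting graph on the level-$i$
classes. Distinct siblings at level $i$ have two further properties.
\begin{enumerate}
\item[(S1)] Their closed neighborhoods in $G_i[Z]$ differ, since they agree at
all higher levels.
\item[(S2)] If they are nonadjacent, every distance between them is $r_{i+1}$,
since their parent is a clique of $G_{i+1}$.
\end{enumerate}
For a nonroot class $B$, let $N[B]$ consist of $B$ and its adjacent siblings.

\begin{definition}[Frames and width]
A \emph{frame} at a level-$0$ class consists of that class alone. A frame at any
other class consists of a child $B_0$, called the \emph{center}, a family $\NN$
with $B_0\in\NN\subseteq N[B_0]$, and a frame at each member of $\NN$. Its
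\emph{size} is its number of leaves. The largest size of a frame at the root is
$\wid(Z)$.
\end{definition}

The largest size $s(C)$ of a frame at $C$ can be computed from
\begin{equation}\label{eq:width}
 s(C)=\max_{B_0\text{ a child of }C}\ \sum_{B\in N[B_0]}s(B),
\end{equation}
with $s=1$ at level $0$. A frame can be pruned to any smaller positive size: at
a lowest node with $|\NN|\ge2$, removing a member other than the center removes
exactly one leaf.

\subsection{Selecting nonadjacent classes}

\begin{lemma}\label{lem:search}
Let $H$ be a nonempty graph with polynomially bounded nonnegative integer
weights $a_v$. In polynomial time one can find a nonempty independent set $I$
and cliques $K_v\ni v$, for $v\in I$, such that every $p:V(H)\to\mathbb R_{\ge0}$
satisfies
\[
 \sum_u a_up(u)\le\sum_{v\in I}a_v\Bigl(\tfrac34p(N_H[v])+\tfrac14p(K_v)\Bigr).
\]
\end{lemma}
\begin{proof}
Start with a single vertex. A move inserts one vertex, or two nonadjacent
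vertices, and removes their neighbors from $I$. Make moves as long as one
increases $\sum_{v\in I}a_v^2$. This takes polynomially many steps.

For $u\notin I$, let $\sigma_u$ be the total weight of its neighbors in $I$, and
let $m_u$ be their largest weight (zero if there are none). Local optimality
gives $a_u^2\le m_u\sigma_u$. Call $u$ \emph{tight} if $a_u>\frac34\sigma_u$. A
tight vertex has $m_u>0$; assign it to one neighbor in $I$ of weight $m_u$. Let
$K_v$ consist of $v$ and the vertices assigned to it.

For tight $u$ we have $m_u>\frac9{16}\sigma_u$, so $e_u=\sigma_u-m_u$ is less
than $m_u$. Therefore
\[
 a_u^2-e_u^2>\tfrac9{16}(m_u+e_u)^2-e_u^2\ge\tfrac9{16}m_u^2 .
\]
If nonadjacent $u,u'$ were both assigned to $v$, inserting them would raise the
potential by at least $a_u^2+a_{u'}^2-e_u^2-e_{u'}^2-a_v^2>0$. Hence $K_v$ is a
clique.

Now compare the coefficients of $p(u)$. On the right, the coefficient is $a_u$
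for $u\in I$, and $\frac34\sigma_u\ge a_u$ for $u\notin I$ that is not tight. For
tight $u$ it is $\frac34\sigma_u+\frac14m_u\ge\sqrt{m_u\sigma_u}\ge a_u$.
\end{proof}

Define sets $U_C\subseteq C$ from the bottom of the class tree upward. At level
$0$ let $U_C=C$. At any other class $C$, apply Lemma~\ref{lem:search} to the
graph on its children, with weights $a_B=w(U_B)$. This gives an independent set
$I_C$ and cliques $K_B$. Let $U_C=\bigcup_{B\in I_C}U_B$. Write $U(Z)$ for the set
at the root, and put $U(\varnothing)=\varnothing$.

For the analysis, extend any function $p:Z\to\mathbb R_{\ge0}$ from the leaves
to all classes by
\begin{equation}\label{eq:load}
 \hat p(C)=\max_{B_0\in I_C}\Bigl(\frac34\sum_{B\in N[B_0]}\hat p(B)
 +\frac14\sum_{B\in K_{B_0}}\hat p(B)\Bigr),
\end{equation}
starting from $\hat p(\{v\})=p(v)$ at level $0$.

\begin{lemma}[Tree rounding]\label{lem:tree}
The set $U(Z)$ is an ultrametric, and
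$\sum_{v\in Z}w_vp(v)\le\hat p(Z)\,w(U(Z))$. In particular,
$w(U(Z))\ge w(Z)/\wid(Z)$.
\end{lemma}
\begin{proof}
At level $i+1$ we join ultrametrics of diameter at most $r_i$. By (S2), all
distances between them equal $r_{i+1}$, so the union is an ultrametric. By
induction and Lemma~\ref{lem:search},
\[
 \sum_{v\in C}w_vp(v)\le\sum_{B\text{ a child of }C}\hat p(B)\,w(U_B)
 \le\hat p(C)\,w(U_C).
\]
For $p\equiv1$, comparing \eqref{eq:load} with \eqref{eq:width} gives
$\hat p(Z)\le\wid(Z)$.
\end{proof}

\subsection{Biases add over a neighborhood}

We use the following special case of \cite[Theorem~2]{aprile}. Let $\tau_c(J)$ be
the least cost, under $c$, of a vertex set meeting every induced $P_3$ of $J$.

\begin{theorem}[Aprile, Drescher, Fiorini and Huynh]\label{thm:aprile}
Suppose a graph $J$ has no two distinct twins and has a vertex adjacent to all
others. Then there is a nonzero $c:V(J)\to\mathbb Z_{\ge0}$ such that either
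\textup{(i)} $c(V(J))\le2\tau_c(J)$, or \textup{(ii)} $c\ge1$ everywhere and
$c(V(J))\le2\tau_c(J)+1$.
\end{theorem}

Let $\NN$ be a family of level-$i$ siblings. A set $D\subseteq Z$
\emph{distinguishes} $\NN$ if the closed neighborhoods of its members in
$G_i[Z]$ have pairwise different intersections with $D$. By (S1), such a set of
size at most $|\NN|-1$ can be built greedily: each new point splits a group of
members that are not yet distinguished.

\begin{lemma}\label{lem:neighborhood}
Let $\theta>0$, let $B_0\in\NN\subseteq N[B_0]$, and let $D$ distinguish $\NN$.
Let $\mathbf U\subseteq Z$ be a random ultrametric with
$\beta(x\in\mathbf U)>\theta$ for all $x\in D$. For $B\in\NN$, let $E_B$ be an
event that implies $\mathbf U\cap B\ne\varnothing$ and has $\beta(E_B)>\theta$.
Put $E=\bigcup_{B\in\NN}E_B$. Then, for every nonempty clique $\KK\subseteq\NN$,
\[
 \sum_{B\in\NN}\beta(E_B)\le\beta(E),\qquad
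 \sum_{B\in\KK}\beta(E_B)\le\beta(E)-\frac\theta2(|\NN|-1).
\]
\end{lemma}
\begin{proof}
Write $E_\KK=\bigcup_{B\in\KK}E_B$. We first show that
\begin{equation}\label{eq:clique}
 \beta(E_\KK)\ge\sum_{B\in\KK}\beta(E_B)+\theta(|\KK|-1).
\end{equation}
If $|\KK|\ge2$, some $x\in D$ lies in the closed neighborhoods of some but not
all members of $\KK$. It splits $\KK$ into nonempty parts $\KK_1,\KK_2$, and it
belongs to no member of the clique $\KK$. Together with any point from each
part, $x$ induces a $P_3$. Thus \eqref{eq:add} applies to $E_{\KK_1}$,
$E_{\KK_2}$ and $\{x\in\mathbf U\}$, and \eqref{eq:clique} follows by induction.

Next, take the graph induced on $\NN$ and contract each maximal group of twins
of this graph. The resulting graph $J$ satisfies the hypotheses of
Theorem~\ref{thm:aprile}. Each vertex $\mathcal C$ of $J$ is a clique of $\NN$,
so $\beta(E_{\mathcal C})\ge\sum_{B\in\mathcal C}\beta(E_B)>0$. For the first
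assertion it suffices to show $\sum_{\mathcal C}\beta(E_{\mathcal C})\le\beta(E)$.
Take $c$ from the theorem ($c=1$ if $J$ has one vertex), and let
\[
 \zeta=\sum_{\mathcal C\in V(J)}c(\mathcal C)\,
 \bigl(2\cdot\mathbf 1_{E_{\mathcal C}}-1\bigr).
\]
The vertices whose events occur induce no $P_3$ in $J$. Hence
$\zeta\le c(V(J))-2\tau_c(J)$ always. Since $\E\zeta>0$, case (i) is impossible.
In case (ii) we have $\zeta\le1$ on $E$ and $\zeta\le-1$ off $E$. Therefore
$\sum_{\mathcal C}\beta(E_{\mathcal C})\le\E\zeta\le\beta(E)$.

Finally, $\beta(E)-\sum_{B\in\KK}\beta(E_B)$ is at least $\theta(|\KK|-1)$ by
\eqref{eq:clique}, and at least $\theta(|\NN|-|\KK|)$ by the first assertion.
Averaging these bounds gives the second assertion.
\end{proof}

\begin{lemma}[Threshold rounding]\label{lem:threshold}
Let $\delta\le\theta\le1/2$ and $Z_\theta=\{v:z_v>\theta\}$. Unless a cut is found,
\[
 w(U(Z_\theta))\ge\sum_{v\in Z_\theta}w_v\Bigl(z_v+\frac\theta9(1-z_v)\Bigr).
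\]
\end{lemma}
\begin{proof}
Assume $Z=Z_\theta$ is nonempty. To \emph{test a frame} of size $m$, test the set
consisting of its leaves and a distinguishing set for each of its families
$\NN$. The numbers $|\NN|-1$ sum to $m-1$, so fewer than $2m$ points are needed.
If the test passes, let $E_C$ be the event that $\mathbf U$ contains a leaf of
the frame below $C$. These events have bias above $\theta$, so
Lemma~\ref{lem:neighborhood} applies at every node. Its first inequality gives
$1\ge\beta(E_Z)>m\theta$.

Consequently, if $\wid(Z)\ge1/\theta$, a frame of size
$\lceil1/\theta\rceil=O(\log n)$ fails its test and we have a cut. Otherwise
every frame is small enough to test.

Put $\kappa=\theta/9$ and $p(v)=(1-\kappa)z_v+\kappa$. Test the frame that uses,
at each node, a maximizing center $B_0$ in \eqref{eq:load} and the family
$\NN=N[B_0]$. If it passes, we claim that its nodes satisfy
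\[
 \hat p(C)\le(1-\kappa)\beta(E_C)+\kappa .
\]
At a leaf this is an equality. At any other node, induction and
Lemma~\ref{lem:neighborhood} give
\[
 \hat p(C)\le(1-\kappa)\Bigl(\beta(E_C)-\frac\theta8(|\NN|-1)\Bigr)+\kappa|\NN|,
\]
and the claim follows from $(1-\kappa)\theta/8\ge\kappa$. Thus $\hat p(Z)\le1$,
and Lemma~\ref{lem:tree} completes the proof.
\end{proof}

\section{Points of nearly zero bias}\label{sec:zero}

Threshold rounding gains nothing on points of nearly zero bias. We now retain a
substantial part of them together with all points of bias close to $1$. Let
\[
 M=\{v:-\eta\le z_v\le1/2\},\qquad Q=\{v:z_v>1-t\}.
\]

\subsection{Linked sets have small width}

A lower bound on pair probabilities can take the place of positive bias. It is
enough to have this bound for suitable twins of the points concerned.

\begin{definition}
Let $Z\subseteq Y\subseteq X$. The set $Z$ is \emph{$\alpha$-linked in $Y$} if the
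following holds for every $i$ and all distinct $u,x\in Z$ at graph distance at
most two in $G_i[Z]$. There are points $u',x'$, in the level-$i$ classes of $Y$
containing $u$ and $x$ respectively, with $y_{u'x'}\ge\alpha$. We call $(u',x')$
a \emph{link} for $(u,x)$ at level $i$.
\end{definition}

\begin{lemma}\label{lem:linked}
Suppose $z_v\ge-\eta$ on $Y$, and $Z\ne\varnothing$ is $\alpha$-linked in $Y$,
where $\gamma\le\alpha\le1$. Unless a cut is found,
\begin{enumerate}
\item[\textup{(a)}] every $H_i(Z)$ has maximum degree at most $2/\alpha^2$, and
\item[\textup{(b)}] $\wid(Z)\le(2/\alpha)^{\log_2(1+2/\alpha^2)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
A \emph{splitting tree} is a full binary tree whose leaves are distinct points of
$Z$. Each internal node has a label $(i,x)$, with $x\in Z$, such that
$\{u,v,x\}$ induces a $P_3$ in $G_i$ whenever $u,v$ are leaves below different
children of the node. The levels $i$ must be nondecreasing toward the root.
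Deleting leaves and suppressing nodes with one child preserves these
conditions.

\smallskip\noindent\emph{A splitting tree with more than $2/\alpha$ leaves gives
a cut.} Prune it to $\lfloor2/\alpha\rfloor+1$ leaves. For each leaf $u$, with
parent labeled $(i,x)$, choose a link $(u',x_u')$ for $(u,x)$ at level $i$. Test
the $O(1/\alpha)$ points that occur in labels or links, and suppose the test
passes.

For a node $e$, let $E_e$ be the event that $u'\in\mathbf U$ for some leaf $u$
below $e$. Each $u'$ is a twin of $u$ in $G_j[Y]$ for the level $j$ of every
ancestor of $u$. So if a node labeled $(i,x)$ has children $e,f$, the events
$E_e$, $E_f$ and $\{x\in\mathbf U\}$ never all occur. If $f$ is a leaf $u$, the
same holds with $x'_u$ in place of $x$. By \eqref{eq:overlap} and \eqref{eq:add},
\[
 \beta(E_e\cup E_f)\ge
 \begin{cases}
  \beta(E_e)+2\alpha&\text{if $f$ is a leaf},\\
  \beta(E_e)+\beta(E_f)-\eta&\text{in all cases}.
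 \end{cases}
\]
The event of a leaf has bias at least $-\eta$. Use the first bound when a child
is a leaf and the second otherwise. By induction, the event of an internal node
with $m$ leaves has bias at least $\eta+(\alpha-\eta)m$. Since
$\alpha-\eta\ge\alpha/2$, the bias at the root exceeds $1$. This is impossible,
so the test fails.

\smallskip\noindent\emph{Proof of (a).} Suppose the class of $v$ has degree above
$2/\alpha^2$ in $H_i(Z)$. Pick points $u_1,\dots,u_m$ in distinct neighboring
classes, where $m=\lfloor2/\alpha^2\rfloor+1=O(\log n)$. Choose a link
$(u_j',v_j')$ for each $(u_j,v)$ at level $i$, and test all points of these
links. If the test passes, the expected number of these links contained in
$\mathbf U$ is at least $\alpha m>2/\alpha$. Find an outcome containing more than
$2/\alpha$ of them. The corresponding points $u_j$ form a clique of $G_i$.
Indeed, if $u_j,u_k$ were nonadjacent, then $u_j,v,u_k$ would induce a $P_3$, and
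so would the retained points $u_j',v_j',u_k'$.

The points of this clique lie in distinct level-$i$ classes of $Z$. Take the
highest level $i'\ge i$ at which they are not all twins in $G_{i'}[Z]$. Split
them by a point $x\in Z$ that lies in some but not all of their closed
neighborhoods at that level. Use the label $(i',x)$ and recurse on both parts.
This builds a splitting tree with more than $2/\alpha$ leaves, which gives a cut.

\smallskip\noindent\emph{Proof of (b).} Define $q=1$ on the level-$0$ classes of
$Z$. For any other class $C$, let $q(C)$ be the maximum of $q(B)$ over its
children and of $q(B)+q(B')$ over distinct children lying in a common $N[B_0]$.

We can build a splitting tree with $q(C)$ leaves, all in $C$, whose labels have
levels below that of $C$. To join the trees of level-$i$ children
$B,B'\in N[B_0]$, use a label $(i,x)$ chosen as follows. If $B,B'$ are adjacent,
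take $x$ in exactly one of their closed neighborhoods, using (S1). Otherwise
take $x\in B_0$. Hence $q(Z)\le2/\alpha$ unless a cut is found.

Put $k=\log_2(1+2/\alpha^2)\ge1$. We show $s(C)\le q(C)^k$ by induction. For a
child $B_0$, let $q_1\ge q_2$ be the two largest values of $q$ on $N[B_0]$, with
$q_2=0$ if $N[B_0]=\{B_0\}$. By (a),
\[
 \sum_{B\in N[B_0]}s(B)\le q_1^k+(2^k-1)q_2^k\le(q_1+q_2)^k\le q(C)^k .
\]
The middle step holds because $(a+q_2)^k-a^k$ is nondecreasing in $a\ge0$ and
equals $(2^k-1)q_2^k$ at $a=q_2$.
\end{proof}

\subsection{The first projection}\label{sec:first}

To try all projection directions, we first reduce the dimension. The
deterministic Johnson--Lindenstrauss lemma~\cite{eio} takes $m$ rational vectors
and a fixed $\varepsilon>0$. In polynomial time it finds a linear map into
dimension $O(\log m)$ that preserves their norms within a factor
$1\pm\varepsilon$.

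Compute a rational factorization $\Gamma(y)=PDP^{\mathsf T}$ with $D$ diagonal.
Approximating the entries of $D^{1/2}$ within a factor $1\pm\varepsilon$ gives
rational versions of the $b_v$, and changes the norm of each linear combination
by at most that factor. Apply the lemma to their sums and differences, and
rescale. With $\varepsilon$ small enough, we obtain rational vectors
$\varphi_v\in\mathbb R^d$, where $\log n\le d=O(\log n)$, such that
\begin{equation}\label{eq:jl}
 1\le\|\varphi_v\|^2\le2,\qquad
 \|\varphi_u\pm\varphi_v\|^2\le2\|b_u\pm b_v\|^2 .
\end{equation}

Let $\Lambda=\{\xi\in\frac1{10}\mathbb Z^d:\|\xi\|\le4\sqrt d\}$. By a volume
bound $|\Lambda|=2^{O(d)}$, so $\Lambda$ can be enumerated in polynomial time.
For the analysis, let $g$ be a standard Gaussian vector. Round its coordinates
independently and without bias to neighboring multiples of $1/10$, and call the
result $\xi$. Gaussian concentration and Hoeffding's inequality give
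\begin{equation}\label{eq:grid}
 \Pr[\xi\notin\Lambda]\le n^{-2},\qquad
 \Pr\bigl[|\ip{\xi-g}{\psi}|\ge a\bigr]\le2e^{-200a^2/\|\psi\|^2}
 \quad(a>0,\ \psi\ne0).
\end{equation}

\begin{lemma}[Separation]\label{lem:separation}
In deterministic polynomial time one can find $R\subseteq M$ such that
$w(R)\ge(\log n)^{-1/100}w(M)$ and $\|b_u+b_v\|^2>\Delta$ for all $u,v\in R$.
\end{lemma}

The proof is in Appendix~\ref{app:separation}. Fix this set $R$, and put
$Y=R\cup Q$. For $u,v\in R$, equation \eqref{eq:antipodal} gives
$y_{uv}>(\Delta-4\eta)/8\ge\gamma$. For $u\in Y$ and $v\in Q$, the test of
$\{u,v\}$ gives
\begin{equation}\label{eq:Qpairs}
 y_{uv}\ge y_u+y_v-1\ge(1-t-\eta)/2\ge t .
\end{equation}
Thus $Y$ is $\gamma$-linked in itself. By Lemma~\ref{lem:linked}(a), unless a cut
is found,
\begin{equation}\label{eq:degree}
 \text{every $H_i(Y)$ has maximum degree at most $2/\gamma^2=O(\log n)$.}
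\end{equation}

\subsection{The second projection}

We now improve the link parameter from $\gamma$ to $t$. A point may lie in many
violations at many levels. Nevertheless, we will need to control only
$O(\log^3n)$ vectors on its behalf.

\begin{lemma}\label{lem:second}
Assume \eqref{eq:degree}. In deterministic polynomial time one can find
$Z\subseteq R$ such that $w(Z)=\Omega(w(R))$, the set $Z$ is $t$-linked in $Y$,
and no violation inside $Z\cup Q$ meets $Q$.
\end{lemma}
\begin{proof}
All classes in this proof are classes of $Y$. Give each class a
\emph{representative}: a level-$0$ class is represented by its point, and every
other class inherits the representative of a child of largest cardinality. Let
$\pi_i(u)$ represent the level-$i$ class of $u$. Whenever
$\pi_{i+1}(u)\ne\pi_i(u)$, the class of $u$ at least doubles. So $\pi_i(u)$ takes
at most $1+\log_2n$ values.

Each point $a$ represents its class on an initial interval of levels
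$0,\dots,\ell(a)$. Let $W(a)$ be the set of representatives of the classes
within distance two of the class of $a$ in $H_{\ell(a)}(Y)$. By
\eqref{eq:degree}, $|W(a)|=O(\log^2n)$. Suppose $a,c$ represent classes within
distance two in some $H_i(Y)$. Then
\begin{equation}\label{eq:orientation}
 c\in W(a)\quad\text{or}\quad a\in W(c).
\end{equation}
To see this, say $\ell(a)\le\ell(c)$. Both points are still representatives at
level $\ell(a)\ge i$. They are still within distance two, because threshold
graphs only gain edges.

For $u\in R$, consider the vectors
\[
 \varphi_u-\varphi_a\quad\text{and}\quad\varphi_a+\varphi_c,
 \qquad a\in\{\pi_0(u),\dots,\pi_h(u)\},\quad c\in W(a).
\]
Let $\Psi(u)$ consist of those of squared norm at most $80t$. Then
$|\Psi(u)|=O(\log^3n)$. Define
\[
 Z(\xi)=\{u\in R:\ip\xi{\varphi_u}\ge2\text{ and }
 |\ip\xi\psi|\le1\text{ for all }\psi\in\Psi(u)\}.
\]
For the random $\xi$ of Section~\ref{sec:first}, \eqref{eq:jl} and
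\eqref{eq:grid} show that $\ip\xi{\varphi_u}\ge2$ with probability $\Omega(1)$.
Each of the other conditions fails with probability
$e^{-\Omega(1/t)}=(\log n)^{-\omega(1)}$. So each $u\in R$ satisfies
$\Pr[u\in Z(\xi),\ \xi\in\Lambda]=\Omega(1)$. Choose $\xi\in\Lambda$ maximizing
$w(Z(\xi))$, and put $Z=Z(\xi)$. Then $w(Z)=\Omega(w(R))$.

Let $u,x\in Z$ be distinct and within distance two in $G_i[Y]$. Put $a=\pi_i(u)$
and $c=\pi_i(x)$. We claim that
\begin{equation}\label{eq:four}
 \max\{y_{ux},y_{uc},y_{ax},y_{ac}\}\ge t .
\end{equation}
Suppose not. By \eqref{eq:antipodal} and \eqref{eq:jl}, each of
$\varphi_u+\varphi_x$, $\varphi_u+\varphi_c$, $\varphi_a+\varphi_x$ and
$\varphi_a+\varphi_c$ has squared norm at most $2(8t+4\eta)\le20t$. Taking
differences, $\varphi_u-\varphi_a$ and $\varphi_x-\varphi_c$ have squared norm at
most $80t$. These two vectors lie in $\Psi(u)\cup\Psi(x)$, and by
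\eqref{eq:orientation} so does $\varphi_a+\varphi_c$. Hence
\[
 4\le\ip\xi{\varphi_u+\varphi_x}
 =\ip\xi{\varphi_u-\varphi_a}+\ip\xi{\varphi_a+\varphi_c}
 +\ip\xi{\varphi_x-\varphi_c}\le3,
\]
a contradiction. This proves \eqref{eq:four}, so $Z$ is $t$-linked in $Y$.

Finally, suppose $\{v,u,x\}\subseteq Z\cup Q$ induces a $P_3$ in $G_i$, with
$v\in Q$. By \eqref{eq:four} or \eqref{eq:Qpairs}, the level-$i$ classes of $u$
and $x$ contain points $u',x'$ with $y_{u'x'}\ge t$. The triple $\{v,u',x'\}$ is
also a violation. It passed its test, so $y_{u'x'}\le1-y_v<t/2$, a
contradiction.
\end{proof}

\begin{corollary}\label{cor:zero}
Unless a cut is found, one can compute $U_0\subseteq M$ such that $Q\cup U_0$ is
an ultrametric and $w(U_0)\ge(\log n)^{-1/100-o(1)}\,w(M)$.
\end{corollary}
\begin{proof}
Take $Z$ from Lemma~\ref{lem:second} and let $U_0=U(Z)$. By
Lemmas~\ref{lem:tree} and~\ref{lem:second}, $Q\cup U_0$ has no violation. If
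$Z\ne\varnothing$, Lemma~\ref{lem:linked}(b) with $\alpha=t$ gives
\[
 \wid(Z)\le\exp\bigl(O((\log\log\log n)^2)\bigr)=(\log n)^{o(1)}.
\]
The weight bound now follows from Lemmas~\ref{lem:tree}, \ref{lem:separation}
and~\ref{lem:second}.
\end{proof}

\section{Algorithm and approximation analysis}

\subsection{The rounding procedure}

Algorithm~\ref{alg:round} combines the two roundings. It stops and returns a cut
as soon as any check or test fails.

\begin{algorithm}[H]
\caption{\textsc{RoundOrCut}$(X,\rho,w,y)$}\label{alg:round}
\begin{algorithmic}[1]
\State Perform the initial checks of Section~\ref{sec:tests}
\For{$\theta=\delta,2\delta,4\delta,\dots,1/2$}
 \State Compute $U(Z_\theta)$ and perform the test of Lemma~\ref{lem:threshold}
\EndFor
\State Compute $R$ by Lemma~\ref{lem:separation}, and put $Y=R\cup Q$
\State Verify \eqref{eq:degree}, or find a cut by Lemma~\ref{lem:linked}(a)
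\State Compute $Z$ by Lemma~\ref{lem:second}
\State Apply Lemma~\ref{lem:linked} to $Z$ with $\alpha=t$, and put $U_0=U(Z)$
\State \Return the heaviest of the sets $U(Z_\theta)$ and $Q\cup U_0$
\end{algorithmic}
\end{algorithm}

\subsection{Charging the fractional cost}

Define $\gain(U)=w(U)-\sum_vw_vz_v$. Then $w(X\setminus U)=T-\gain(U)$, so we
need a set of gain at least $\delta T$.

\begin{lemma}\label{lem:polar}
Suppose no cut is found, and $\gain(U(Z_\theta))<\delta T$ for every $\theta$
used by the algorithm. Then
\[
 \sum_{z_v>0}w_vz_v(1-z_v)\le2\delta^{1/30}T
 \qquad\text{and}\qquad w(M)\ge T/2 .
\]
\end{lemma}
\begin{proof}
Put $P=\sum_{z_v<0}w_v|z_v|$ and
\[
 f_-(\theta)=\sum_{0<z_v\le\theta}w_vz_v(1-z_v),\qquad
 f_+(\theta)=\theta\sum_{z_v>\theta}w_v(1-z_v).
\]
Their sum is $f(\theta)=\sum_{z_v>0}w_v(1-z_v)\min\{z_v,\theta\}$. Thus
$f(\delta)\le\delta T$ and $f(2\theta)\le f(\theta)+f_+(\theta)$. Since
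$\theta\le1/2$, Lemma~\ref{lem:threshold} gives
\begin{equation}\label{eq:gain}
 \delta T>\gain(U(Z_\theta))\ge\tfrac19f_+(\theta)-2f_-(\theta)+P .
\end{equation}
Substituting $f_-=f-f_+$ yields
$f_+(\theta)\le\frac{18}{19}(f(\theta)+\delta T)$. Hence doubling $\theta$
multiplies $f(\theta)+\delta T$ by at most $37/19$, and
\[
 f(1)\le2\delta T\,(37/19)^{\log_2(1/\delta)}
 =2T\delta^{\log_2(38/37)}\le2\delta^{1/30}T .
\]
This is the first assertion.

At $\theta=\delta$, inequality \eqref{eq:gain} gives $P\le3\delta T$. So the
points with $z_v<-\eta$ contribute at most $2P/\eta\le T/8$ to $T$. The points
with $z_v>1/2$ contribute at most $2f(1)\le T/8$. The rest comes from $M$, whence
$(1+\eta)w(M)\ge3T/4$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:round}]
Every step of Algorithm~\ref{alg:round} is deterministic and takes polynomial
time, since all tested sets have $O(\log n)$ points. Suppose no cut is found. Then
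all candidate sets are ultrametrics. If some $U(Z_\theta)$ has gain at least
$\delta T$, we are done. Otherwise Lemma~\ref{lem:polar} applies. Using
$z_v\le1$ on $Q$ and Corollary~\ref{cor:zero}, we get
\begin{align*}
 \gain(Q\cup U_0)
 &\ge w(U_0)-\sum_{0<z_v\le1-t}w_vz_v\\
 &\ge w(U_0)-2\delta^{1/30}T/t\\
 &\ge\bigl((\log n)^{-1/100-o(1)}-(\log n)^{-1/60+o(1)}\bigr)T .
\end{align*}
The $o(1)$ terms depend only on $n$. As $\delta=(\log n)^{-1/2+o(1)}$, the gain is
at least $\delta T$.
\end{proof}

\subsection{Running time and rational weights}\label{sec:time}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
First keep the assumption of integer weights at most $3n^2$. For each integer
$k=0,\dots,w(X)$, consider the $0/1$ polytope
\[
 \mathcal P_k=\operatorname{conv}\{y^U:U\text{ an ultrametric subset},\
 w(X\setminus U)\le k\}.
\]
The ellipsoid method decides whether a $0/1$ polytope is empty in
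oracle-polynomial time, given a separation oracle; full dimension is not
required~\cite[Theorem~6.4.1]{gls}. Answer a query $y$ as follows. If
$\sum_vw_v(1-y_v)\le k$ is violated, return this inequality. Otherwise run
Algorithm~\ref{alg:round}. If it returns a cut, pass the cut to the ellipsoid
method. If it returns a set $U$, record $U$ and stop this run. In that case
$w(X\setminus U)\le2(1-\delta)k$.

A run that records no set receives only answers that are valid both for
$\mathcal P_k$ and for the empty polytope. It must report emptiness, so
$\mathcal P_k=\varnothing$. The run with $k=\OPT$ therefore records a set, and the
best recorded set has deletion cost at most $2(1-\delta)\OPT$. Each cut comes
from Gaussian elimination or from a linear program of polynomial size, and so has
polynomial encoding length.

For rational weights, compute a $3$-approximate hitting set of the violations by
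local ratio, and let $\omega$ be its weight. If $\omega=0$, return it. Otherwise
put $\mu=\omega/n^2$ and
\[
 w'_v=\bigl\lceil\min\{w_v,3\omega\}/\mu\bigr\rceil\le3n^2 .
\]
The deletion set $A$ computed for $w'$ satisfies
\[
 \mu\,w'(A)\le2(1-\delta)(\OPT+n\mu)\le2(1-\delta)(1+3/n)\OPT\le(2-\delta)\OPT,
\]
where $\OPT$ refers to $w$. The right side is below $3\omega$, so $A$ contains no
point with $w_v\ge3\omega$. Hence $w(A)\le\mu\,w'(A)\le(2-\delta)\OPT$.
\end{proof}

\subsection{Tree metrics}

\begin{proof}[Proof of Corollary~\ref{cor:tree}]
For $o\in X$, let $(u|v)_o=\frac12(\rho(o,u)+\rho(o,v)-\rho(u,v))$. We use a
classical characterization~\cite{gromov,ss}: a finite metric space containing $o$
embeds in a tree if and only if, for every three distinct points other than $o$,
the least of their three products $(\cdot|\cdot)_o$ is attained at least twice.

For distinct $u,v\in X\setminus\{o\}$, put
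$\rho_o(u,v)=3\operatorname{diam}(X)-(u|v)_o$. These values lie between
$2\operatorname{diam}(X)$ and $3\operatorname{diam}(X)$, so they define a metric.
A set $U\subseteq X\setminus\{o\}$ is an ultrametric under $\rho_o$ exactly when
$U\cup\{o\}$ is a tree metric under $\rho$. Apply Theorem~\ref{thm:main} to
$\rho_o$ for every $o$, and return the best solution. Some optimal solution
retains a point, and that choice of $o$ gives the guarantee, after decreasing
$c$ if necessary.
\end{proof}

\appendix
\section{Proof of the separation lemma}\label{app:separation}

Assume $w(M)>0$. Say that $u,v\in M$ \emph{conflict} if
$\|b_u+b_v\|^2\le\Delta$. No point conflicts with itself. For $S\subseteq M$, let
$\vc(S)$ be the least weight of a vertex cover of the conflicts inside $S$. For a
standard Gaussian vector $g$, put $S_g=\{u\in M:\ip g{\varphi_u}\ge\lambda\}$.

\begin{lemma}\label{lem:chain}
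$\E\vc(S_g)\le e^{-8\lambda^2}w(M)$.
\end{lemma}
\begin{proof}
For each possible set $S_g$, fix a maximum fractional matching of its conflicts
with vertex capacities $w$. Let $m_g(u)\le w_u$ be the total value of the
matching at $u$. Linear programming duality and the usual rounding give
$\vc(S_g)\le\sum_um_g(u)$. Suppose for a contradiction that
$\Pi=\E\sum_um_g(u)$ exceeds $e^{-8\lambda^2}w(M)$. Define a distribution of
pairs $(u,g)$ by
\[
 \E_*F(u,g)=\frac1\Pi\,\E\sum_{u\in M}m_g(u)F(u,g).
\]
Its density is at most $e^{8\lambda^2}$ relative to choosing $u$ in proportion to
$w$ and $g$ independently.

For $0\le k\le L$, let
\[
 F_{k,u}(g)=\max\bigl\{\ip g{\varphi_u+\epsilon\varphi_x}:
 x\in M,\ \epsilon=\pm1,\ \|b_u+\epsilon b_x\|^2\le k\Delta\bigr\},
\]
and let $\Phi_k(u)=\E F_{k,u}(g)$. The choice $x=u$, $\epsilon=-1$ is always
allowed. By \eqref{eq:jl}, every vector in this maximum has norm at most
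$\sqrt{2L\Delta}=1/8$. So $F_{k,u}$ is $\frac18$-Lipschitz, and the standard bound
on a maximum of $2n$ Gaussians gives
\begin{equation}\label{eq:max}
 0\le\Phi_k(u)\le\tfrac18\sqrt{2\log(2n)}\le\tfrac14\sqrt{\log n}.
\end{equation}

Let $\zeta$ be any of the four variables $\pm(F_{k,u}(\pm g)-\Phi_k(u))$. For
fixed $u$, Gaussian concentration gives
$\E e^{32\lambda\zeta}\le e^{(32\lambda)^2/128}=e^{8\lambda^2}$. The density bound
then gives $\E_*e^{32\lambda\zeta}\le e^{16\lambda^2}$. By Jensen's inequality,
\begin{equation}\label{eq:tilt}
 \bigl|\E_*F_{k,u}(\pm g)-\E_*\Phi_k(u)\bigr|\le\lambda/2 .
\end{equation}

Now let $u,v\in S_g$ conflict, and let $k<L$. Let $(x,\epsilon)$ attain
$F_{k,v}(-g)$. The triangle inequality for squared distances, applied to $b_u$,
$-b_v$ and $\epsilon b_x$, gives $\|b_u-\epsilon b_x\|^2\le(k+1)\Delta$.
Therefore
\[
 F_{k+1,u}(g)\ge\ip g{\varphi_u-\epsilon\varphi_x}
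 =\ip g{\varphi_u+\varphi_v}+F_{k,v}(-g)\ge2\lambda+F_{k,v}(-g).
\]
Sum over both orientations of each conflict, weighted by the matching, and take
expectations. This gives $\E_*F_{k+1,u}(g)\ge2\lambda+\E_*F_{k,u}(-g)$. By
\eqref{eq:tilt}, $\E_*\Phi_{k+1}(u)\ge\E_*\Phi_k(u)+\lambda$. Hence
$\E_*\Phi_L(u)\ge L\lambda\ge\frac12\sqrt{\log n}$, contradicting \eqref{eq:max}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:separation}]
Put $S'_\xi=\{u\in M:\ip\xi{\varphi_u}\ge2\lambda\}$. For each $\xi\in\Lambda$,
delete from $S'_\xi$ a $2$-approximate vertex cover of its conflicts. Let $R$ be
the heaviest set that remains. It contains no conflict.

To bound its weight, couple $g$ and $\xi$ as in Section~\ref{sec:first}. By
\eqref{eq:jl}, \eqref{eq:grid} and the Gaussian tail estimate, each $u\in M$
satisfies
\begin{align*}
 \Pr[u\in S'_\xi\setminus S_g]&\le2e^{-100\lambda^2},\\
 \Pr[u\in S'_\xi]&\ge\Pr[\ip g{\varphi_u}\ge3\lambda]-2e^{-100\lambda^2}
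 \ge2e^{-5\lambda^2},
\end{align*}
since $\lambda$ is large. Also $\vc(S'_\xi)\le\vc(S_g)+w(S'_\xi\setminus S_g)$.
Lemma~\ref{lem:chain} now gives
\[
 \E\bigl[w(S'_\xi)-2\vc(S'_\xi)\bigr]
 \ge\bigl(2e^{-5\lambda^2}-2e^{-8\lambda^2}-4e^{-100\lambda^2}\bigr)w(M).
\]
Outcomes with $\xi\notin\Lambda$ contribute at most $n^{-2}w(M)$ to this
expectation. It follows that
$w(R)\ge e^{-5\lambda^2}w(M)\ge(\log n)^{-1/100}w(M)$.
\end{proof}

\end{document}
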